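\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amssymb,amsthm,geometry,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ha}{\mathcal{H}^1}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\Pro}{\mathcal{P}}
\newcommand{\Co}{\mathcal{C}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Optimal boundary regularity of planar polyharmonic functions through a monotonicity formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

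\begin{document}
\maketitle

\begin{abstract}
For every $m\geq1$, we find a monotone quantity for planar $m$-harmonic functions clamped on a set that meets all the circles around a point. It implies that solutions of the Dirichlet problem for $(-\Delta)^m$ in any bounded simply connected domain are of class $C^{m-1,1/2}$ up to the boundary. This exponent is optimal, and extends to all orders the estimates of Beurling ($m=1$) and of Kondrat'ev, Kop\'a\v{c}ek, Lekveishvili and Oleinik ($m=2$). We also show that the connected supports minimizing compliance plus length, for a clamped plate and in every higher order, are finite trees made of regular points, triple junctions and endpoints.
\end{abstract}

\tableofcontents

\section{Introduction}

Fix an integer $m\geq1$, a bounded open set $\Om\subset\R^2$ and a load $f\in L^q(\Om)$, where $q\in[1,\infty]$ satisfies
$$\sigma:=m+\frac12-\frac2q>0.$$
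This means $q>4/3$ when $m=1$, and is no restriction when $m\geq2$. We consider the variational solution of
\begin{equation}\label{eq_dir}
(-\Delta)^mu=f\ \text{ in }\Om,\qquad u\in H^m_0(\Om),
\end{equation}
and we extend $u$ and $f$ by zero to the plane. For $m=1$ this describes a membrane, and for $m=2$ a clamped plate.

How regular is $u$ at the boundary if $\Om$ is only known to be simply connected? For $m=1$, Beurling's estimate \cite{Be} says that no boundary point is worse than the tip of a straight slit, so that $u\in C^{1/2}$. For $m=2$, where the maximum principle is lost, the corresponding $C^{1,1/2}$ estimate was proved in 1984 by Kondrat'ev, Kop\'a\v{c}ek, Lekveishvili and Oleinik \cite{KKLO}.

For $m\geq3$ the question has, to our knowledge, remained open. Kozlov showed that straight corners are never more singular than the slit \cite{Ko}, \cite[Ch.~8]{KMR}. Mayboroda and Maz'ya proved that, for smooth loads, $\nabla^{m-1}u$ is bounded in every planar domain \cite{MM1}, and they studied its continuity by a Wiener test \cite{MM2}. Lemenant and Mougenot obtained $C^{m-1,\alpha}$ regularity in Reifenberg-flat domains \cite{LM}. In a simply connected domain, hole filling gives $C^{m-1,\alpha}$ regularity for some small $\alpha>0$.

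We show here that the exponent is $1/2$ for every $m$. The idea comes from the work of Labourie, Lemenant and Nahon on Griffith minimizers \cite{LLN}. They found a monotonicity formula for biharmonic functions by passing to conformal polar coordinates and checking the sign of its derivative one circle at a time. We construct such a formula in every order, and we use it to study a shape optimization problem as well. Two definitions are needed. We write $B_{x,r}$ for the open disk of center $x$ and radius $r$, and $B_r=B_{0,r}$.

\begin{definition}[Admissible set]
A closed set $K\subset\R^2$ is \emph{admissible in} $B_{x,R}$ if it meets $\partial B_{x,r}$ for every $r\in(0,R)$.
\end{definition}

\begin{definition}[Optimal support]
For a closed set $\Sigma$, let $u_\Sigma$ solve \eqref{eq_dir} in $\Om\setminus\Sigma$, and let $\Co(\Sigma)=\int fu_\Sigma=\int|\nabla^mu_\Sigma|^2$ be its compliance. Given $\lambda>0$, an \emph{optimal support} is a minimizer of
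$$\Co(\Sigma)+\lambda\Ha(\Sigma)$$
among continua (nonempty compact connected sets) $\Sigma\subset\overline\Om$.
\end{definition}

For $m=2$, one is looking for the best connected frame along which to clamp a loaded plate. Optimal supports exist by the theorems of Blaschke and Go\l\k{a}b. Indeed $\Co(\Sigma)$ is the supremum of $\int(2fv-|\nabla^mv|^2)$ over $v\in C_c^\infty(\Om\setminus\Sigma)$, so it is lower semicontinuous for Hausdorff convergence.

The model singularities in both problems are the \emph{slit solutions}
\begin{equation}\label{eq_slit}
U(re^{i\theta})=r^{m-\frac12}\sum_{j=0}^{m-1}\alpha_j\sin^{m+j}\Big(\frac{\theta-\theta_0}2\Big)\cos^{m-1-j}\Big(\frac{\theta-\theta_0}2\Big),\quad\theta_0\leq\theta\leq\theta_0+2\pi,
\end{equation}
with $\theta_0,\alpha_j\in\R$. They are $m$-harmonic outside the half-line $e^{i\theta_0}\R_+$ and clamped along it.

\subsection{Main results}

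We begin with the boundary regularity theorem.

\begin{theorem}\label{main1}
Let $R=\diam\Om$. Assume that, for some $r_0\in(0,R]$, the set $\R^2\setminus\Om$ is admissible in $B_{x,r_0}$ for all $x\in\partial\Om$. Then the solution of \eqref{eq_dir} belongs to $C^{m-1,1/2}(\R^2)$, and
$$|\nabla^{m-1}u(x)-\nabla^{m-1}u(y)|\leq C(m,q)\Big(\frac R{r_0}\Big)^{1/2}R^\sigma\|f\|_{L^q}\,|x-y|^{1/2}.$$
Every bounded simply connected domain satisfies the assumption with $r_0=R$. The exponent $1/2$ cannot be improved in this class, even for bounded $f$.
\end{theorem}

The monotonicity formula behind this estimate is Theorem \ref{th_mono}. It also classifies blow-ups, and this leads to our second result. A \emph{finite tree} is a continuum that contains no simple closed curve and is a finite union of arcs meeting only at their extremities.

\begin{theorem}\label{main2}
There is $\alpha=\alpha(m,q)>0$ with the following property. Every optimal support $\Sigma$ that is not a single point is a finite tree. Moreover, each $x\in\Sigma\cap\Om$ (each $x\in\Sigma$ if $\Om$ is convex) is of one of three types.
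\begin{itemize}
\item[(i)] Near $x$, $\Sigma$ is a $C^{1,\alpha}$ curve passing through $x$.
\item[(ii)] Near $x$, $\Sigma$ consists of three arcs, $C^{1,\alpha}$ up to $x$, which meet there at $120$ degrees.
\item[(iii)] $x$ is an endpoint of $\Sigma$. Every sequence $r_n\to0$ has a subsequence along which $r_n^{1/2-m}u_\Sigma(x+r_n\cdot)$ converges in $H^m_{\rm loc}(\R^2)$ to a nonzero slit solution, and $(\Sigma-x)/r_n$ converges locally in Hausdorff distance to its half-line.
\end{itemize}
\end{theorem}

For $m=1$ the problem was studied by Buttazzo and Santambrogio \cite{BS}, with a length constraint. The regularity of its penalized version, for sufficiently regular $\Om$, is due to Chambolle, Lamboley, Lemenant and Stepanov \cite{CLLS}, who follow Bonnet's blow-up method \cite{Bo}. See \cite{BL} for the $p$-Laplacian. We know of no earlier regularity result for $m\geq2$. We do not claim that the half-line in (iii) is independent of the subsequence.

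\subsection{Organization of the paper}

Section \ref{sec_prel} fixes the notation and collects standard facts. Section \ref{sec_mono} contains the monotonicity formula and its consequences for growth and blow-ups. The step that allows every $m$ to be treated at once is Lemma \ref{lem_alg}, which locates the zeros of a polynomial. In Section \ref{sec_supp} we estimate the cost of modifying an optimal support and deduce that it is a finite tree. Theorems \ref{main1} and \ref{main2} are proved in Section \ref{sec_proof}.

\section{Preliminaries}\label{sec_prel}

\subsection{Notions on clamped functions}

\noindent{\bf Notations.} We identify $\R^2$ with $\mathbb C$ and set $\T=\R/2\pi\Z$. We write $a\lesssim b$ if $a\leq Cb$ with $C=C(m,q)$, and $a\approx b$ if $a\lesssim b\lesssim a$. The tensor of all derivatives of order $m$ is $\nabla^mu$, and $\langle u,v\rangle=\int\nabla^mu\cdot\nabla^mv$. By Sobolev's inequality and scaling,
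\begin{equation}\label{eq_sob}
\Big|\int fw\Big|\lesssim r^{\frac12+\sigma}\|f\|_{L^q}\|\nabla^mw\|_{L^2}\qquad\text{for }w\in H^m_0(B_{x,r}).
\end{equation}

For a closed set $K$ and a disk $B$, let $H^m_K(B)$ be the closure in $H^m(B)$ of the functions in $C^\infty(\overline B)$ that vanish near $K$. If $u\in H^m_K(B)$ and $\eta\in C_c^\infty(B)$, then $\eta u\in H^m_0(B\setminus K)$. We set
$$\Sol_K(B)=\{u\in H^m_K(B):\Delta^mu=0\text{ in }B\setminus K\}.$$
Such functions satisfy $\langle u,v\rangle=0$ for all $v\in H^m_0(B\setminus K)$.

\medskip
\noindent{\bf Normalized energy.} We let
$$\om_u(x,r)=\frac1r\int_{B_{x,r}}|\nabla^mu|^2,\qquad u_{x,r}=r^{\frac12-m}u(x+r\,\cdot),$$
so that $\om_{u_{x,r}}(0,\rho)=\om_u(x,r\rho)$. The center is omitted when it is the origin.

\begin{lemma}\label{lem_poinc}
Let $A=B_1\setminus\overline B_{1/2}$. Assume that $K$ meets $\partial B_r$ for all $r\in(1/2,1)$, and let $u\in H^m_K(B_1)$. Then
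$$\|u\|_{H^m(A)}\lesssim\|\nabla^mu\|_{L^2(A)},\qquad\|u\|_{H^m(B_1)}\lesssim\|\nabla^mu\|_{L^2(B_1)}.$$
If $u\in\Sol_K(B_1)$, then also $\om_u(1)\approx\|u\|^2_{H^m(A)}$.
\end{lemma}

\begin{proof}
If $u$ is smooth and vanishes near $K$, each of its derivatives vanishes somewhere on each circle of $A$. Poincar\'e's inequality on these circles, together with density, gives the first bound. The second follows from $\|g\|_{L^2(B_1)}\lesssim\|\nabla g\|_{L^2(B_1)}+\|g\|_{L^2(A)}$. Finally, let $\eta\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$. For $u\in\Sol_K(B_1)$, the relation $\langle u,\eta u\rangle=0$ gives $\int_{B_{1/2}}|\nabla^mu|^2\lesssim\|u\|^2_{H^m(A)}$.
\end{proof}

\subsection{Notions on continua}

A point $y$ of a continuum $\Sigma$ is a \emph{non-cut point} if $\Sigma\setminus\{y\}$ is connected. We use two classical facts.
\begin{itemize}
\item[(T1)] A continuum of finite length is locally connected, and its connected relatively open subsets are arcwise connected \cite[Ch.~3]{Fa}, \cite[Ch.~8]{Na}.
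\item[(T2)] A continuum with more than one point and only finitely many non-cut points is a finite tree. Its non-cut points are its endpoints \cite[Th.~9.28]{Na}.
\end{itemize}
The \emph{vertices} of a finite tree are its endpoints and its branch points. They divide it into finitely many \emph{edges}.

\section{A monotonicity formula for polyharmonic functions}\label{sec_mono}

To $u\in H^m(B_1)$ we associate
$$\psi(s,\theta)=e^{-(m-\frac12)s}u(e^{s+i\theta}),\qquad(s,\theta)\in(-\infty,0)\times\T.$$
Since $-\Delta(r^\nu e^{ik\theta})=(k^2-\nu^2)r^{\nu-2}e^{ik\theta}$, we have
\begin{equation}\label{eq_P}
(-\Delta)^mu=e^{-(m+\frac12)s}P(\partial_s,-i\partial_\theta)\psi,\qquad P(z,k)=\prod_{j=0}^{m-1}\big(k^2-(z+a_j)^2\big),
\end{equation}
where $a_j=m-\frac12-2j$. A symmetric polynomial in $z,z'$ is a polynomial in $z+z'$ and $zz'$, so we may write
\begin{equation}\label{eq_c}
\frac{P(z,k)+P(z',k)}2=\sum_{l,j\geq0}c_{lj}(k)\,(z+z')^l(zz')^j.
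\end{equation}
Each $c_{lj}$ is a real even polynomial of degree at most $2m-l-2j$. For an even polynomial $p(k)=\sum p_\beta k^{2\beta}$ we put
$$p[\varphi,\chi]=\sum_\beta p_\beta\int_\T\partial_\theta^\beta\varphi\,\partial_\theta^\beta\chi\,d\theta,\qquad p[\varphi]=p[\varphi,\varphi].$$

\begin{definition}
For $0\leq l\leq2m$, let $y_l(s)=\sum_jc_{lj}[\partial_s^j\psi(s,\cdot)]$. We define
$$\M(u,e^s)=-\sum_{l=1}^{2m}\frac{d^{\,l-1}y_l}{ds^{\,l-1}}(s).$$
\end{definition}

By the bound on the degrees, $y_0$ involves derivatives of $\psi$ of order at most $m$, and $y_l$ with $l\geq1$ involves derivatives of order at most $m-1$. Hence $\M$ is well defined as a distribution in $s$. It is quadratic in $u$, and $\M(u_r,\rho)=\M(u,r\rho)$.

\subsection{Monotonicity for functions clamped on an admissible set}

\begin{theorem}\label{th_mono}
Let $K$ be admissible in $B_1$ and $u\in\Sol_K(B_1)$. Then $\M(u,\cdot)$ is a locally absolutely continuous function on $(0,1]$, with the following properties.
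\begin{itemize}
\item[(i)] It is nondecreasing: $r\,\partial_r\M(u,r)=y_0(\log r)\geq0$ for almost every $r$.
\item[(ii)] $\M(u,r)\approx\om_u(r)$ for all $r\in(0,1]$.
\item[(iii)] If $\diam(K\cap\partial B_t)\geq t/4$ for all $t\in(r/2,r)$, then $\M(u,r/2)\leq\gamma^2\M(u,r)$, where $\gamma=\gamma(m)\in(0,1)$.
\item[(iv)] It is constant if and only if $u$ is a slit solution.
\end{itemize}
\end{theorem}

\begin{remark}
For $m=2$ one finds $c_{00}=k^4-\frac52k^2+\frac9{16}$, $c_{01}=2k^2+\frac12$ and $c_{02}=1$, so (i) is the derivative obtained in \cite{LLN}. For $m=3$, with $X=k^2-\frac14$,
$$c_{00}=X(X-2)(X-6),\quad c_{01}=3X^2-3X+4,\quad c_{02}=3X+5,\quad c_{03}=1.$$
Properties (i) and (ii) contain a sharp Phragm\'en--Lindel\"of theorem: if $K$ is admissible in every $B_R$, $u\in\Sol_K(B_R)$ for all $R$, and $\liminf_{R\to\infty}\om_u(R)=0$, then $u=0$.
\end{remark}

The proof rests on three lemmas. The first is a weighted identity in the spirit of \cite{MM1}, where different weights are used.

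\begin{lemma}\label{lem_id}
For $u\in H^m(B_1)$ and $\zeta\in C_c^\infty(-\infty,0)$,
$$\Big\langle u,\frac{\zeta(\log|x|)}{|x|}u\Big\rangle=\sum_{l=0}^{2m}(-1)^l\int\zeta^{(l)}y_l\,ds.$$
\end{lemma}

\begin{proof}
Both sides are continuous on $H^m(B_1)$, so we may take $u$ smooth. By \eqref{eq_P}, the left side equals $\iint\zeta\psi\,P(\partial_s,-i\partial_\theta)\psi\,d\theta\,ds$. Consider the linear map that sends $p(k)z^az'^b$ to $p[\partial_s^a\psi,\partial_s^b\psi]$. It is unchanged when $z$ and $z'$ are exchanged, and it turns multiplication by $z+z'$ into $d/ds$. Applying it to \eqref{eq_c} gives
$$\int_\T\psi\,P(\partial_s,-i\partial_\theta)\psi\,d\theta=\sum_ly_l^{(l)}.$$
We multiply by $\zeta$ and integrate by parts.
\end{proof}

We next determine the signs of the coefficients at half-integers, by an argument of Hermite--Biehler type.

\begin{lemma}\label{lem_alg}
Let $k\in\frac12+\Z$.
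\begin{itemize}
\item[(a)] For $1\leq j\leq m$, we have $c_{0j}(k)\approx|k|^{2(m-j)}$.
\item[(b)] If $|k|>m$, then $c_{00}(k)\approx|k|^{2m}$.
\item[(c)] If $|k|<m$, then $c_{00}(k)=0$ and $c_{10}(k)<0$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $F(z)=P(z,k)$. From \eqref{eq_c},
\begin{equation}\label{eq_even}
\frac{F(z)+F(-z)}2=\sum_{j=0}^mc_{0j}(k)(-z^2)^j,\qquad c_{10}(k)=\frac{F'(0)}2.
\end{equation}
The sets $\{-a_j\}$ and $\{a_j-1\}$ coincide. Setting $x_j=k+a_j\in\Z$, we get
$$F(z)=\prod_j(k+a_j+z)(k-a_j-z)=\prod_j(x_j+z)(x_j-1-z).$$
Let $n_j=x_j-1$ if $x_j\geq1$, and $n_j=-x_j$ otherwise. The $x_j$ are distinct and have the same parity, so the $n_j$ are \emph{distinct} nonnegative integers. In both cases the factor takes the same form:
\begin{equation}\label{eq_fact}
F(z)=\prod_j(n_j-z)(n_j+1+z)=\prod_j\big(n_j(n_j+1)-z-z^2\big).
\end{equation}
It follows that
$$\frac{F(z)}{F(-z)}=\prod_{[a,b]}\frac{z-a}{z-b},$$
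where $[a,b]$ runs over the $2m$ intervals $[n_j,n_j+1]$ and $[-n_j-1,-n_j]$.

For $\operatorname{Im}z>0$, the argument of $(z-a)/(z-b)$ is minus the angle under which $[a,b]$ is seen from $z$. The intervals are bounded and have disjoint interiors, so the sum of these angles lies in $(0,\pi)$. Hence $F(z)/F(-z)\neq-1$. The even real polynomial in \eqref{eq_even} therefore has only real zeros. Its leading coefficient is $(-1)^m$, so it equals $\prod_{l=1}^m(\rho_l^2-z^2)$ with $\rho_l\in\R$. In other words, $c_{0j}(k)$ is the elementary symmetric function of degree $m-j$ of $\rho_1^2,\dots,\rho_m^2$.

The numbers $\pm a_j$ are exactly the half-integers in $(-m,m)$. If $|k|>m$, then $F(0)=\prod(k^2-a_j^2)>0$, so no $\rho_l$ vanishes and all the $c_{0j}(k)$ are positive.

If $|k|<m$, then $F(0)=0$, so exactly one $n_j$ is zero. By \eqref{eq_fact},
$$F(z)=-\Pi\,\big(z+(1-\tau)z^2+O(z^3)\big),$$
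where
$$\Pi=\prod_{n_j\neq0}n_j(n_j+1)>0,\qquad\tau=\sum_{n_j\neq0}\frac1{n_j(n_j+1)}<\sum_{n\geq1}\frac1{n(n+1)}=1.$$
Thus $c_{10}(k)=-\Pi/2<0$ and $c_{01}(k)=\Pi(1-\tau)>0$. So exactly one $\rho_l$ vanishes, and $c_{0j}(k)>0$ for all $j\geq1$.

Finally, the homogeneous part of $P$ of top degree is $(k^2-z^2)^m$. Hence $c_{0j}(k)\sim\binom mjk^{2(m-j)}$ as $|k|\to\infty$, which turns positivity into the stated bounds.
\end{proof}

Let $\Pro\subset H^m(\T)$ be the set of restrictions of slit solutions to the unit circle. It is the union of the translates of the $m$-dimensional space $\Pro_0$ corresponding to $\theta_0=0$. In the rest of this subsection $\|\cdot\|$ is the norm of $L^2(\T)$, and
$$N(s)=\sum_{j+\beta\leq m}\|\partial_s^j\partial_\theta^\beta\psi(s,\cdot)\|^2.$$
We denote by $N_1(s)$ the same sum restricted to $j\geq1$.

\begin{lemma}\label{lem_circle}
Let $K$ be admissible in $B_1$ and $u\in H^m_K(B_1)$. There is $C=C(m)$ such that, for almost every $s<0$,
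\begin{gather}
N_1+\dist_{H^m(\T)}(\psi(s,\cdot),\Pro)^2\lesssim y_0,\label{eq_c1}\\
N\lesssim y_0+\|\psi\|^2,\qquad\|\psi\|^2\lesssim Cy_0-y_1,\label{eq_c2}\\
N\lesssim y_0\quad\text{if }\ \diam(K\cap\partial B_{e^s})\geq e^s/4.\label{eq_c3}
\end{gather}
\end{lemma}

\begin{proof}
Along a subsequence, convergence in $H^m(B_1)$ implies the convergence of all these quantities for almost every $s$. So we may assume that $u$ is smooth and vanishes near $K$. Fix $s$ and rotate so that $e^s\in K$.

As in the angular inequality of \cite{LLN}, we use half-integer frequencies. Each $\varphi=\partial_s^j\psi(s,\cdot)$ vanishes near $\theta=0$ and $\theta=2\pi$, so its restriction to $[0,2\pi]$ extends to a smooth antiperiodic function. Hence, on $[0,2\pi]$,
$$\varphi=\sum_{k\in\frac12+\Z}\widehat\varphi_ke^{ik\theta},\qquad\text{and}\qquad p[\varphi]=2\pi\sum_kp(k)|\widehat\varphi_k|^2$$
for every even polynomial $p$. Split $\psi(s,\cdot)=\varphi^-+\varphi^+$ into the frequencies $|k|<m$ and $|k|>m$. Lemma \ref{lem_alg} gives
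\begin{equation}\label{eq_high}
N_1+\|\varphi^+\|^2_{H^m(0,2\pi)}\lesssim y_0.
\end{equation}
The function $\varphi^-$ lies in a fixed finite-dimensional space $E$, so the first part of \eqref{eq_c2} follows. In $y_1$, the terms with $j\geq1$ and those with $j=0$, $|k|>m$ are $O(y_0)$ by \eqref{eq_high}. The remaining terms add up to at most $-c\|\varphi^-\|^2$ with $c=c(m)>0$, by Lemma \ref{lem_alg}(c). This gives the second part.

Let $J_\theta\varphi=(\varphi,\varphi',\dots,\varphi^{(m-1)})(\theta)$. The space $E$ has the basis $\sin^l(\theta/2)\cos^{2m-1-l}(\theta/2)$, $0\leq l\leq2m-1$, so the kernel of $J_0$ on $E$ is $\Pro_0$. By \eqref{eq_high}, $J_0\varphi^-=-J_0\varphi^+=O(y_0^{1/2})$. Hence $\varphi^-$ is at distance $O(y_0^{1/2})$ from $\Pro_0$, and \eqref{eq_c1} follows.

Every element of $E$ can be written $e^{-i(m-\frac12)\theta}Q(e^{i\theta})$ with $\deg Q\leq2m-1$. As $Q$ cannot have two zeros of order $m$ unless it vanishes,
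\begin{equation}\label{eq_inj}
(J_0,J_{\theta_1})\text{ is injective on }E\text{ for every }\theta_1\in(0,2\pi).
\end{equation}
In the situation of \eqref{eq_c3}, we can choose the rotation so that $K$ contains both $e^s$ and $e^{s+i\theta_1}$, with $\theta_1\in[\frac14,\pi]$. Then $J_{\theta_1}\varphi^-=O(y_0^{1/2})$ as well. By \eqref{eq_inj} and compactness in $\theta_1$, we get $\|\varphi^-\|^2\lesssim y_0$, which proves \eqref{eq_c3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_mono}]
We proceed in four steps.

\medskip\noindent\emph{Monotonicity.} The function $\zeta(\log|x|)u/|x|$ belongs to $H^m_0(B_1\setminus K)$. So Lemma \ref{lem_id} gives $\sum_ly_l^{(l)}=0$, that is, $\frac d{ds}\M(u,e^s)=y_0$ in distributions. The function $y_0$ is integrable on bounded subintervals of $(-\infty,0)$, and it is nonnegative by \eqref{eq_c1}. This proves (i) and the absolute continuity.

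By scaling it suffices to prove (ii) and (iii) for $r=1$. Let $I=(-\log2,0)$, and fix $\zeta\in C_c^\infty(I)$ with $\zeta\geq0$ and $\int\zeta=1$. Set
\begin{gather*}
D=\int_Iy_0\,ds=\M(u,1)-\M(u,\tfrac12),\qquad W=\int_IN\,ds,\\
\overline\M(u)=\int\zeta(s)\M(u,e^s)\,ds=\sum_{l\geq1}(-1)^l\int\zeta^{(l-1)}y_l\,ds.
\end{gather*}
By Lemma \ref{lem_poinc}, $W\approx\om_u(1)$. Moreover
$$D+|\overline\M(u)|\lesssim W,\qquad\overline\M(u)\leq\M(u,1)\leq\overline\M(u)+D.$$
This already gives $\M(u,1)\lesssim\om_u(1)$.

\medskip\noindent\emph{Positivity.} We use the approximation argument of \cite{LLN}. Let $\phi_n\to u$ in $H^m(B_1)$, with $\phi_n$ smooth and vanishing near $K$. Since $0\in K$, each $\phi_n$ vanishes near $K_n=K\cup\overline B_{\eps_n}$ for some $\eps_n\in(0,\frac12)$. Take $\eta\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$, and let $v_n=\eta\phi_n+(1-\eta)u$. Let $u_n\in\Sol_{K_n}(B_1)$ minimize $\langle v,v\rangle$ over $v\in v_n+H^m_0(B_1\setminus K_n)$. Then $u_n-u\in H^m_0(B_1\setminus K)$, so
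$$\langle u_n-u,u_n-u\rangle=\langle u_n,u_n\rangle-\langle u,u\rangle\leq\langle v_n,v_n\rangle-\langle u,u\rangle\longrightarrow0.$$
The function $\M(u_n,\cdot)$ is nondecreasing and vanishes on $(0,\eps_n)$, hence $\overline\M(u_n)\geq0$. Since $\overline\M$ is continuous on $H^m(B_1)$, we obtain $\M(u,1)\geq\overline\M(u)\geq0$. By scaling, $\M(u,r)\geq0$ for every $r$. In particular $D\leq\M(u,1)$.

\medskip\noindent\emph{Lower bound.} For $l\geq2$, $y_l$ is a linear combination of the $\|\partial_s^j\partial_\theta^\beta\psi\|^2$ with $j+\beta\leq m-1$. Hence $|y_l'|\lesssim(NN_1)^{1/2}\lesssim(Ny_0)^{1/2}$. Integrating these terms by parts once in $\overline\M(u)$, we find
$$-\int\zeta y_1\,ds\leq\overline\M(u)+C(DW)^{1/2}.$$
By \eqref{eq_c2}, Poincar\'e's inequality in $s$ and \eqref{eq_c1},
$$W\lesssim D+\int_I\|\psi\|^2\,ds\lesssim D+\int\zeta\|\psi\|^2\,ds\lesssim D+\overline\M(u)+(DW)^{1/2}.$$
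Young's inequality gives $W\lesssim D+\overline\M(u)\leq2\M(u,1)$, which completes (ii).

\medskip\noindent\emph{Decay and equality case.} Under the hypothesis of (iii), \eqref{eq_c3} gives $D\gtrsim W\gtrsim\M(u,1)$, which is the claim. If $\M$ is constant, then $y_0=0$, and by \eqref{eq_c1} $\psi$ is an element of $\Pro$ independent of $s$. Conversely, for a slit solution all the $y_l$ are constant, and so is $\M$.
\end{proof}

The equality case is stable in the following sense.

\begin{proposition}\label{prop_comp}
Let $K_n$ be admissible in $B_1$, and let $u_n\in\Sol_{K_n}(B_1)$ be such that $\om_{u_n}(1)$ is bounded. Assume that $\M(u_n,1)-\M(u_n,\rho)\to0$ for every $\rho\in(0,1)$. Then a subsequence converges in $H^m(B_1)$ to a slit solution.
\end{proposition}

\begin{proof}
For every interval $J=(\log\rho,0)$, the functions $\psi_n$ are bounded in $H^m(J\times\T)$, and \eqref{eq_c1} gives
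\begin{equation}\label{eq_tend}
\int_J\Big(N_1(\psi_n)+\dist_{H^m(\T)}(\psi_n(s,\cdot),\Pro)^2\Big)ds\longrightarrow0.
\end{equation}
A diagonal subsequence thus converges in every $L^2(J\times\T)$ to a function $\varphi(\theta)$. Since $\Pro$ is closed in $L^2(\T)$, we have $\varphi\in\Pro$.

The $m$-th derivative of an element $\chi$ of $\Pro$ is smooth except for one jump, and $\|\chi\|_{H^{m+1/4}(\T)}\lesssim\|\chi\|$. By interpolation, for every $\eps>0$,
$$\|\chi-\varphi\|_{H^m(\T)}\leq\eps(\|\chi\|+\|\varphi\|)+C_\eps\|\chi-\varphi\|\qquad\text{for all }\chi\in\Pro.$$
We apply this to an element $\chi$ nearest to $\psi_n(s,\cdot)$ and use \eqref{eq_tend}. This yields $\psi_n\to\varphi$ in $H^m(J\times\T)$, so $u_n$ converges in $H^m(B_1\setminus\overline B_\rho)$ for each $\rho$. Finally, $\|u_n\|^2_{H^m(B_\rho)}\lesssim\rho\,\om_{u_n}(1)$ by Theorem \ref{th_mono} and Lemma \ref{lem_poinc}, so the convergence holds in $H^m(B_1)$.
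\end{proof}

\subsection{Growth and blow-ups in the presence of a load}

\begin{proposition}\label{prop_load}
There is $\kappa=\kappa(m,q)\in(0,\min(1,2\sigma))$ with the following property. Let $K$ be admissible in $B_R$, and let $u\in H^m_K(B_R)$ solve $(-\Delta)^mu=f$ in $B_R\setminus K$. Set $G=\om_u(R)+R^{2\sigma}\|f\|_{L^q}^2$.
\begin{itemize}
\item[(i)] $\om_u(r)\lesssim G$ for all $r\leq R$.
\item[(ii)] If $\diam(K\cap\partial B_t)\geq t/4$ for all $t<R$, then $\om_u(r)\lesssim(r/R)^\kappa G$ for all $r\leq R$.
\item[(iii)] Every sequence $r_n\to0$ has a subsequence along which $u_{r_n}$ converges in $H^m_{\rm loc}(\R^2)$ to a slit solution. Either $\om_u(r)\to0$ as $r\to0$, or all these limits are nonzero.
\end{itemize}
\end{proposition}

\begin{proof}
Write $F=\|f\|_{L^q}$. Let $w^r\in H^m_0(B_r\setminus K)$ solve $(-\Delta)^mw^r=f$. By \eqref{eq_sob}, $\om_{w^r}(r)\lesssim r^{2\sigma}F^2$. Put
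$$h^r=u-w^r\in\Sol_K(B_r),\qquad\mu(r)=\M(h^r,r)^{1/2}.$$
By Theorem \ref{th_mono}(ii),
\begin{equation}\label{eq_mu}
\mu(r)+r^\sigma F\approx\om_u(r)^{1/2}+r^\sigma F.
\end{equation}
The form $\M(\cdot,\rho)$ is quadratic and nonnegative on $\Sol_K(B_\rho)$, so its square root obeys the triangle inequality. For $\rho\leq r$ we have $h^r-h^\rho=w^\rho-w^r$ in $B_\rho$, and therefore
\begin{equation}\label{eq_tri}
\big|\mu(\rho)-\M(h^r,\rho)^{1/2}\big|\lesssim(r/\rho)^{1/2}r^\sigma F.
\end{equation}

Monotonicity now gives $\mu(\rho)\leq\mu(r)+Cr^\sigma F$ for $\rho\in[r/2,r]$. Summing over dyadic scales, the same holds for all $\rho\leq r$, with a larger $C$. This proves (i) and shows that $\mu(r)$ has a finite limit $\mu_0$ as $r\to0$.

Under the hypothesis of (ii), Theorem \ref{th_mono}(iii) and \eqref{eq_tri} give $\mu(r/2)\leq\gamma\mu(r)+Cr^\sigma F$. Iterating, we obtain (ii) for any $\kappa$ such that $2^{-\kappa/2}>\max(\gamma,2^{-\sigma})$.

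By \eqref{eq_tri}, $\M(h^r,\rho r)\to\mu_0^2$ as $r\to0$, for every fixed $\rho\in(0,1]$. Hence Proposition \ref{prop_comp} applies to the rescalings of $h^{r_n}$, while those of $w^{r_n}$ tend to zero. This gives convergence in $H^m(B_1)$. Applying it to the sequences $Lr_n$, for integers $L\geq1$, and taking a diagonal subsequence, we get convergence in $H^m_{\rm loc}(\R^2)$. By \eqref{eq_mu}, $\om_u(r)\to0$ if $\mu_0=0$, and $\liminf_{r\to0}\om_u(r)>0$ otherwise.
\end{proof}

\section{Study of optimal supports}\label{sec_supp}

Let $\Sigma$ be an optimal support with more than one point. We write $u=u_\Sigma$ and $r_1=\frac12\diam\Sigma$. Whenever we deal with $\Sigma$, constants denoted by $C$ may depend on $m,q,\Om,f,\lambda$ and $\Sigma$.

For each $x\in\Sigma$, the connected set $\Sigma$ is admissible in $B_{x,r_1}$. So Proposition \ref{prop_load} applies at $x$, with $K=\Sigma\cup(\R^2\setminus\Om)$. In terms of
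$$g(x,r)=\om_u(x,r)+r^{2\sigma},$$
its first conclusion reads
\begin{equation}\label{eq_g}
g(x,r)\leq C\,g(x,R)\qquad\text{for }x\in\Sigma,\ 0<r\leq R\leq r_1.
\end{equation}

\subsection{The cost of a local modification}

\begin{lemma}\label{lem_cost}
There is $C_0$ with the following property. Let $x\in\Sigma$ and $r\leq r_1/2$, and let $\Sigma'\subset\overline\Om$ be a continuum that coincides with $\Sigma$ outside $\overline B_{x,r}$. Then
$$\Ha(\Sigma)\leq\Ha(\Sigma')+C_0\,r\,g(x,2r).$$
If $\Om$ is convex, the condition $\Sigma'\subset\overline\Om$ can be dropped.
\end{lemma}

\begin{proof}
If $\Om$ is convex, projecting a continuum onto $\overline\Om$ increases neither its length nor its compliance, so $\Sigma$ is optimal among all planar continua. In both cases it is enough to show that $\Co(\Sigma')-\Co(\Sigma)\leq Crg(x,2r)$.

In this proof $\|w\|^2=\langle w,w\rangle$. Let $u'=u_{\Sigma'}$, $v=u_{\Sigma\cup\overline B_{x,r}}$ and $V=H^m_0(\Om\setminus(\Sigma\cup\overline B_{x,r}))$. The function $v$ is the orthogonal projection onto $V$ of both $u$ and $u'$. With $w=u'-v$, this gives
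$$\Co(\Sigma')-\Co(\Sigma)\leq\|u'\|^2-\|v\|^2=\|w\|^2.$$

Take a standard cutoff $\eta\in C_c^\infty(B_{x,2r})$ equal to $1$ near $\overline B_{x,r}$. Both $\Sigma$ and $\Sigma'$ meet $\partial B_{x,t}$ for $r<t<2r$. Lemma \ref{lem_poinc} therefore yields
$$\|\eta u\|\lesssim\|\nabla^mu\|_{L^2(B_{x,2r})},\qquad\|\eta w\|\lesssim\|w\|.$$
Since $(1-\eta)u\in V$, we have $\|u-v\|\leq\|\eta u\|$. Consequently $\|\nabla^mv\|_{L^2(B_{x,2r})}\lesssim\|\nabla^mu\|_{L^2(B_{x,2r})}$.

Next, $(1-\eta)w$ belongs to $V$, so it is orthogonal to $w$. Also $\eta w\in H^m_0(\Om\setminus\Sigma')$ is a test function for $u'$. Using \eqref{eq_sob},
$$\|w\|^2=\langle w,\eta w\rangle=\int f\eta w-\langle v,\eta w\rangle\lesssim\Big(r^{\frac12+\sigma}\|f\|_{L^q}+\|\nabla^mu\|_{L^2(B_{x,2r})}\Big)\|w\|.$$
The required bound follows.
\end{proof}

\subsection{Finiteness of the set of endpoints}

We first show that the normalized energy is small at all points close to, but different from, a given one.

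\begin{lemma}\label{lem_near}
There is $C_1$ such that, for every $x\in\Sigma$ and $\delta\in(0,\frac12]$,
$$\limsup_{y\to x,\ y\in\Sigma\setminus\{x\}}g\big(y,\delta|y-x|\big)\leq C_1\delta.$$
\end{lemma}

\begin{proof}
Let $y_n\to x$ and $r_n=|y_n-x|>0$. After extraction, $(y_n-x)/r_n\to z\in\partial B_1$, and $u_{x,r_n}$ converges in $H^m(B_2)$ to a slit solution $U$. By \eqref{eq_g}, $\om_U(1)\leq C$. Formula \eqref{eq_slit} then gives $|\nabla^mU|\leq C$ almost everywhere outside $B_{1/2}$. Hence $g(y_n,\delta r_n)\to\om_U(z,\delta)\leq C_1\delta$.
\end{proof}

On the other hand, the energy cannot be small at a non-cut point. Removing a neighbourhood of such a point is a classical device for the average distance problem \cite{BOS}.

\begin{lemma}\label{lem_noncut}
If $y$ is a non-cut point of $\Sigma$, then $\limsup_{r\to0}g(y,r)\geq1/C_0$.
\end{lemma}

\begin{proof}
Let $t<r_1/2$. By (T1), the compact set $\Sigma\setminus B_{y,t}$ is covered by finitely many connected relatively open sets whose closures avoid $y$, and these sets can be joined by arcs in $\Sigma\setminus\{y\}$. We obtain a continuum $T$ with $\Sigma\setminus B_{y,t}\subset T\subset\Sigma\setminus\{y\}$.

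Let $D$ be the component of $\Sigma\setminus T$ that contains $y$. It is relatively open and contained in $B_{y,t}$. The closure of every other component meets $T$, so $\Sigma'=\Sigma\setminus D$ is a continuum. Put $r=\sup_{z\in D}|z-y|\in(0,t]$. Since $D$ is connected, $\Ha(D)\geq r$. Lemma \ref{lem_cost} gives $r\leq C_0rg(y,2r)$, and $t$ is arbitrarily small.
\end{proof}

\begin{proposition}\label{prop_tree}
$\Sigma$ is a finite tree.
\end{proposition}

\begin{proof}
Fix $x\in\Sigma$. Choose $\delta$ small in Lemma \ref{lem_near} and apply \eqref{eq_g} at $y$. This shows that $\limsup_{r\to0}g(y,r)<1/C_0$ for all $y\in\Sigma\setminus\{x\}$ close enough to $x$. By Lemma \ref{lem_noncut}, none of these $y$ is a non-cut point. By compactness, $\Sigma$ has finitely many non-cut points, and (T2) applies.
\end{proof}

\section{Proof of the main results}\label{sec_proof}

\begin{proof}[Proof of Theorem \ref{main1}]
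Let $F=\|f\|_{L^q}$ and $\Lambda=R^{1+2\sigma}F^2/r_0$. We claim that
\begin{equation}\label{eq_morrey}
\om_u(y,r)\lesssim\Lambda\qquad\text{for all }y\in\R^2,\ r>0.
\end{equation}
By \eqref{eq_sob}, $\int|\nabla^mu|^2\lesssim R^{1+2\sigma}F^2$, which settles the case $r\geq r_0$. For $y\in\partial\Om$ and $r<r_0$, we use Proposition \ref{prop_load}(i).

For any other $y$, let $d=\dist(y,\partial\Om)$. If $r\geq d$, then $B_{y,r}\subset B_{x,2r}$ for some $x\in\partial\Om$, and \eqref{eq_morrey} follows. If $r<d$, we may assume $y\in\Om$, since otherwise $u=0$ on $B_{y,r}$. For $\rho\leq d$, compare $u$ with the $m$-harmonic function that has the same Dirichlet data on $\partial B_{y,\rho}$. Interior estimates and \eqref{eq_sob} give
$$\om_u(y,\tau\rho)\lesssim\tau\,\om_u(y,\rho)+\tau^{-1}\rho^{2\sigma}F^2\qquad\text{for }0<\tau<1.$$
Iterating with a small fixed $\tau$, we get $\om_u(y,r)\lesssim\om_u(y,d)+d^{2\sigma}F^2\lesssim\Lambda$. This proves \eqref{eq_morrey}. Morrey's Dirichlet growth theorem, applied to $\nabla^{m-1}u\in H^1(\R^2)$, now gives the H\"older estimate.

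If $\Om$ is bounded and simply connected, its complement is connected and unbounded. It is then admissible in every disk centered on $\partial\Om$.

For optimality, let $\Om=B_1\setminus([0,1)\times\{0\})$ and $U=r^{m-1/2}\sin^{2m-1}(\theta/2)$. Take $\eta\in C_c^\infty(B_1)$ equal to $1$ near the origin. Then $\eta U\in H^m_0(\Om)$, and $(-\Delta)^m(\eta U)$ is bounded in $\Om$. The tensor $\nabla^{m-1}U$ is nonzero and homogeneous of degree $1/2$, so it has no better H\"older exponent at the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Proposition \ref{prop_tree}, $\Sigma$ is a finite tree. Let $x\in\Sigma$, with $x\in\Om$ unless $\Om$ is convex. All the competitors below differ from $\Sigma$ only near $x$, so Lemma \ref{lem_cost} applies to them. We distinguish the two cases of Proposition \ref{prop_load}(iii).

\medskip\noindent{\bf Case 1: $\om_u(x,r)\to0$.} By Lemma \ref{lem_noncut}, $x$ is not an endpoint. For $y\in\Sigma\cap B_{x,R}$ we have $g(y,R)\leq2g(x,2R)$. By \eqref{eq_g}, we can therefore fix a small $R$ such that
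$$C_0\,g(y,r)<\tfrac12\qquad\text{for all }y\in\Sigma\cap B_{x,R},\ r\leq R.$$

We claim that $\diam(\Sigma\cap\partial B_{y,t})\geq t/4$ for all such $y$ and all $t\leq R/2$. Otherwise $\Sigma\cap\partial B_{y,t}$ lies in a closed arc $\Gamma$ of this circle, of length at most $t/2$. Every component of $\Sigma\setminus B_{y,t}$ meets the circle, so $\Sigma'=(\Sigma\setminus B_{y,t})\cup\Gamma$ is a continuum. Since $\Ha(\Sigma\cap B_{y,t})\geq t$, Lemma \ref{lem_cost} gives $t/2\leq C_0tg(y,2t)<t/2$, a contradiction.

Proposition \ref{prop_load}(ii) now yields
\begin{equation}\label{eq_power}
g(y,r)\leq C_Rr^\kappa\qquad\text{for }y\in\Sigma\cap B_{x,R},\ r\leq R/2.
\end{equation}
Let $\xi$ be the arclength parametrization of a closed edge. Consider a subarc $\xi([a,b])\subset B_{x,R}$ of length $L=b-a\leq R/4$. Replacing it by its chord produces a continuum that coincides with $\Sigma$ outside $\overline B_{\xi(a),L}$. By Lemma \ref{lem_cost} and \eqref{eq_power},
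$$L-|\xi(b)-\xi(a)|\leq C_R'L^{1+\kappa}.$$
Let $e=(\xi(b)-\xi(a))/L$ be the mean of $\xi'$ on $[a,b]$. Then
$$\frac1L\int_a^b|\xi'-e|^2=1-|e|^2\leq2C_R'L^\kappa.$$
By Campanato's criterion, each edge containing $x$ is of class $C^{1,\kappa/2}$ near $x$, up to its extremity if $x$ is a vertex. If $x$ is not a vertex, we have (i) with $\alpha=\kappa/2$.

Suppose that $x$ is a branch point, and that two edges leave it with an angle smaller than $2\pi/3$. Let $p_1,p_2$ be the points of these edges at arclength $t$ from $x$. For small $t$, the shortest network joining $x,p_1,p_2$ lies in $\overline B_{x,t}$ and has length at most $(2-c)t$, for some fixed $c>0$. Substituting it for the two subarcs gives $ct\leq C_R't^{1+\kappa}$, which is false for small $t$. So all the angles at $x$ are at least $2\pi/3$. There are thus exactly three edges, meeting at $120$ degrees, and we have (ii).

\medskip\noindent{\bf Case 2: all blow-ups at $x$ are nonzero.} Let $r_n\to0$ be such that $u_n=u_{x,r_n}$ converges in $H^m_{\rm loc}(\R^2)$ to a slit solution $U\neq0$, with half-line $\ell$. Set $\Sigma_n=(\Sigma-x)/r_n$.

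Suppose that points $z_n\in\Sigma_n$ converge, along a subsequence, to some $z\notin\ell$. Lemma \ref{lem_poinc}, applied around $z_n$, gives
$$\int_{B_{z_n,t}}u_n^2\lesssim t^{2m}\int_{B_{z_n,t}}|\nabla^mu_n|^2$$
for each fixed $t$ and all large $n$. Since $U$ is smooth near $z$, passing to the limit gives $\int_{B_{z,t}}U^2=O(t^{2m+2})$ as $t\to0$. So all the derivatives of $U$ of order less than $m$ vanish at $z$. The angular part of $U$ then has a second zero of order $m$, which contradicts \eqref{eq_inj}. Hence every limit point of $\Sigma_n$ lies on $\ell$. As $\Sigma_n$ meets every circle $\partial B_t$ with $t<r_1/r_n$, it converges to $\ell$ locally in Hausdorff distance.

It remains to show that $x$ is an endpoint. Otherwise $\Sigma$ contains two arcs $\Gamma_1,\Gamma_2$ that start at $x$, are otherwise disjoint, and contain no vertex except possibly $x$. For large $n$, pick $p_n\in\Gamma_1$ and $p_n'\in\Gamma_2$ at distance $r_n$ from $x$. The convergence of $\Sigma_n$ implies $|p_n-p_n'|=o(r_n)$.

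Fix $\delta\in(0,\frac14)$. Follow $\Gamma_1$ from $p_n$ towards $x$ until it first reaches $\partial B_{p_n,\delta r_n}$, and remove this open subarc from $\Sigma$. What remains has two components, one containing $p_n$ and the other containing $x$ and $p_n'$. Adding the segment $[p_n,p_n']$ gives a continuum which, for large $n$, coincides with $\Sigma$ outside $\overline B_{p_n,\delta r_n}$. By Lemma \ref{lem_cost},
$$\delta r_n\leq o(r_n)+C_0\,\delta r_n\,g(p_n,2\delta r_n).$$
We divide by $\delta r_n$ and use Lemma \ref{lem_near} to get $1\leq2C_0C_1\delta$. This is false for small $\delta$. Hence $x$ is an endpoint, and we have (iii).
\end{proof}

\end{document}
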